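\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cantor}{2^{\N}}
\newcommand{\bS}[1]{\mathbf{\Sigma}^0_{#1}}
\newcommand{\bP}[1]{\mathbf{\Pi}^0_{#1}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\conc}{\mathbin{{}^\smallfrown}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\begin{abstract}
  We show that for every countable ordinal $\alpha$, the Borel functions
  that are not Baire class $\alpha$ have a finite basis under topological
  embeddability, as conjectured by Carroy, Pequignot, and Vidny\'anszky.
  We also extend Solecki's two basis theorems on decompositions of
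  functions to all levels of the Borel hierarchy.
\end{abstract}

\title[Beyond each Baire class]{Finite bases for functions beyond each
  Baire class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

By a \emph{Borel function} we mean a Borel-measurable map from an analytic
metric space to a separable metric space. Such a function is
\emph{$\bS{\eta}$-measurable} if pre-images of open sets are $\bS{\eta}$,
and \emph{Baire class $\alpha$} if it is $\bS{\alpha+1}$-measurable. It is
\emph{$\sigma$-$\bS{\eta}$-measurable} if its domain is covered by countably
many sets on which it is $\bS{\eta}$-measurable, and
\emph{$\sigma$-$\bS{<\xi}$-measurable} if the same holds with an ordinal
$\eta<\xi$ that may depend on the set. We add \emph{with $\bS{\xi}$
witnesses} when the sets in the cover can be chosen to be $\bS{\xi}$.

A \emph{topological embedding} of $\phi\colon X\to Y$ into
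$\phi'\colon X'\to Y'$ is given by topological embeddings
$\pi_X\colon X\to X'$ and $\pi_Y\colon\phi(X)\to\phi'(X')$ satisfying
$\phi'\circ\pi_X=\pi_Y\circ\phi$. A \emph{basis} for a class of functions is
a subclass such that every function in the class admits a topological
embedding from one in the subclass. Two functions with the same domain are
\emph{equivalent} if they differ by a homeomorphism of their images.

Finite bases are known for the discontinuous functions (see
\cite[Proposition 6.2]{CPV}) and, by a theorem of Carroy--Miller, for the
Borel functions that are not Baire class one (see \cite[Theorem 1]{CM}).
Carroy--Pequignot--Vidny\'anszky conjectured that there is one at every
countable level (see \cite[\S7]{CPV}). We prove this conjecture, and
determine the size of the basis up to a constant factor.

\begin{introtheorem}\label{intro:baire}
  For every countable ordinal $\alpha$, the class of Borel functions that
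  are not Baire class $\alpha$ has a finite basis. If $\alpha\ge2$ and
  $\alpha=\omega^{\epsilon_1}+\dots+\omega^{\epsilon_k}$, where
  $\epsilon_1\ge\dots\ge\epsilon_k$, then the least size of such a basis is
  between $k^2$ and $10(k+2)(k+3)$.
\end{introtheorem}

Solecki found finite bases for the Baire-class-one functions that are not
$\sigma$-continuous with closed witnesses, and for those that are not
$\sigma$-continuous at all (see \cite[Theorems 3.1 and 4.1]{Solecki}). The
first result was extended to Borel functions in \cite[Theorem 2]{CM}, and
the problem of its generalization to higher levels is noted in \cite{CMS}.
The second was extended to Borel functions in \cite{Zapletal} (see also
\cite{PS}). We show that both hold at all levels.

\begin{introtheorem}\label{intro:witnesses}
  For all $1\le\eta<\xi<\omega_1$, the class of Borel functions that are not
  $\sigma$-$\bS{\eta}$-measurable with $\bS{\xi}$ witnesses has a finite
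  basis.
\end{introtheorem}

\begin{introtheorem}\label{intro:solecki}
  For all $2\le\xi<\omega_1$, the class of Borel functions that are not
  $\sigma$-$\bS{<\xi}$-measurable has a one-element basis.
\end{introtheorem}

Marks--Montalb\'an obtained the analog of Theorem \ref{intro:solecki} for
functions on $\N^\N$ under the weaker notion of continuous reducibility (see
\cite[Theorem 4.2]{Lutz}). The bases of \cite{CM} work for a stronger notion,
in which $\pi_X$ is closed and $\pi_Y$ extends to a closed embedding of the
closure of $\phi(X)$. The new basis elements have compact domains, so the
first of these conditions is automatic. We do not obtain the second.

Theorems \ref{intro:baire} and \ref{intro:witnesses} rest on the following
canonization theorem. Without its final clause, it is a theorem of
Louveau--Saint Raymond (see \cite{LSR}).

\begin{introtheorem}\label{intro:canonical}
  Suppose that $3\le\xi<\omega_1$ and $P\subseteq\Cantor$ is $\bP{\xi}$.
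  Then there is a finite family $\mathcal{F}$ of Borel functions on
  $\Cantor$ with the following property. If $\phi\colon X\to Y$ is a Borel
  function, $A,B\subseteq X$ are disjoint analytic sets, and no $\bS{\xi}$
  set contains $A$ and is disjoint from $B$, then there is a continuous
  injection $\pi\colon\Cantor\to X$ such that $\pi(P)\subseteq A$,
  $\pi(\Cantor\setminus P)\subseteq B$, and $\phi\circ\pi$ is equivalent to
  a function in $\mathcal{F}$.
\end{introtheorem}

When $\xi$ is infinite, there are infinitely many Borel classes below $\xi$
that $\phi$ might have. The family $\mathcal{F}$ is nevertheless finite
because $\pi$ can lower the class of $\phi$ to a partial sum of a Cantor
normal form. The one exception occurs when $B$ splits into countably many
pieces whose classes approach such a partial sum from below. We then
standardize the rate at which they approach it.

In \S\ref{stages}, we construct a system of true stages. In
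\S\ref{category}, we show that the relevant forms of complexity persist
modulo the meager sets of a suitable topology. In \S\ref{forests}, we prove
the separation principle on which all of our embeddings depend, and in
\S\ref{schemes}, we describe how these embeddings are built. We prove Theorem
\ref{intro:canonical} in \S\ref{canonical}, Theorem \ref{intro:solecki} in
\S\ref{decompositions}, and Theorems \ref{intro:baire} and
\ref{intro:witnesses} in \S\ref{bases}. Throughout, $\lambda$ is a non-zero
countable ordinal and $\xi=1+\lambda$.

\section{True stages}\label{stages}

Here we give a version of the representation theorem of Debs--Saint Raymond
\cite{DSR} and of Montalb\'an's true stages \cite{Montalban} (see also
\cite{DGHT}). The ideas are known, but we include a proof of the exact form
that we need.

Fix an injection $\beta\mapsto n_\beta$ of $\lambda$ into the positive
integers. We will associate a set $L_\beta(t)$ of finite initial segments of
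$t$ with each $\beta\le\lambda$ and $t\in2^{\le\N}$. We then write
$N^\beta_s=\{x\in\Cantor\mid s\in L_\beta(x)\}$, and when $t$ is finite and
non-empty, we use $t^\beta$ to denote the longest element of
$L_\beta(t)\setminus\{t\}$. The \emph{first $n$ elements} of such a set are
its $n$ shortest elements, or all of them if there are fewer.

\begin{proposition}\label{stages:existence}
  Suppose that $\mathcal{C}$ is a countable family of $\bP{\xi}$ subsets of
  $\Cantor$. Then the sets $L_\beta(t)$ can be chosen so that:
  \begin{enumerate}
    \item The set $L_\beta(t)$ contains $\emptyset$. It contains $t$ if $t$
      is finite, and is infinite otherwise.
    \item If $s\in L_\beta(t)$, then
      $L_\beta(s)=\{r\in L_\beta(t)\mid r\sqsubseteq s\}$.
    \item The set $L_0(t)$ consists of all finite initial segments of $t$,
      $L_{\beta+1}(t)\subseteq L_\beta(t)$, and
      $L_\delta(t)=\bigcap_{\beta<\delta}L_\beta(t)$ for limit $\delta$.
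    \item If $t$ is finite and non-empty, then
      $t^{\beta+1}\in L_{\beta+1}(t^\beta)$.
    \item The first $n_\beta$ elements of $L_\beta(t)$ are in
      $L_{\beta+1}(t)$.
    \item The sets $N^\beta_s$ form a basis for a separable metrizable
      topology $\tau_\beta$, these topologies increase with $\beta$, and
      every $\tau_{\beta+\gamma}$-open set is $\bS{1+\gamma}$ with respect
      to $\tau_\beta$.
    \item Every set in $\mathcal{C}$ is $\tau_\lambda$-closed.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Fix non-empty countable families $\mathcal{C}_\beta\subseteq\bP{1+\beta}$,
  for $\beta\le\lambda$, such that $\mathcal{C}\subseteq\mathcal{C}_\lambda$
  and, when $\beta>0$, the complement of each set in $\mathcal{C}_\beta$ is
  a union of sets in $\bigcup_{\gamma<\beta}\mathcal{C}_\gamma$. We define
  $L_\beta$ recursively so that the sets in $\mathcal{C}_\beta$ are
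  $\tau_{\beta+1}$-open. Conditions (1)--(3) imply that the sets $N^\beta_s$
  form clopen bases for an increasing sequence of topologies, starting with
  the usual one. So these topologies are separable and metrizable, and the
  sets in $\mathcal{C}_\beta$ are $\tau_\beta$-closed.

  Given $L_\beta$, fix an enumeration $(C_m)_{m\in\N}$ of
  $\mathcal{C}_\beta$. For each non-empty finite $t$, let $m(t)$ be the
  least $m$ for which $C_m$ meets $N^\beta_{t^\beta}$ but not $N^\beta_t$,
  or $\infty$ if there is none. Set $L_{\beta+1}(\emptyset)=\{\emptyset\}$,
  and let $L_{\beta+1}(t)$ consist of $t$ and the first $n_\beta+m(t)$
  elements of $L_{\beta+1}(t^\beta)$. For $x\in\Cantor$, let
  $L_{\beta+1}(x)$ be the set of sequences that are in $L_{\beta+1}(t)$ for
  all sufficiently long $t\in L_\beta(x)$.

  For finite sequences, conditions (1)--(5) follow by induction on length.
  As $t$ runs through $L_\beta(x)$, the sets $N^\beta_t$ decrease, so $m(t)$
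  takes each finite value at most once. Hence, for each $l$, the sets
  $L_{\beta+1}(t)$ eventually have at least $l$ elements, and the first $l$
  of them stabilize. This yields the conditions for $x$. Note also that a
  sequence which is dropped from $L_{\beta+1}(t)$ never returns. So if
  $s\notin L_{\beta+1}(x)$, then $N^\beta_t\cap N^{\beta+1}_s=\emptyset$ for
  all sufficiently long $t\in L_\beta(x)$, thus $N^{\beta+1}_s$ is
  $\tau_\beta$-closed.

  To see that $C_m$ is $\tau_{\beta+1}$-open, suppose that $x\in C_m$, and
  fix $s\in L_{\beta+1}(x)$ which is not among its first $n_\beta+m$
  elements. If $y\in N^\beta_s\setminus C_m$, then the shortest
  $t\in L_\beta(y)$ with $N^\beta_t\cap C_m=\emptyset$ strictly extends $s$
  and satisfies $m(t)\le m$, so $s\notin L_{\beta+1}(t)$, thus
  $s\notin L_{\beta+1}(y)$. It follows that $N^{\beta+1}_s\subseteq C_m$.

  At a limit ordinal $\delta$, define $L_\delta$ by (3). Given $l\in\N$, fix
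  $\beta<\delta$ such that $n_\gamma\ge l$ whenever $\beta\le\gamma<\delta$.
  By (5) and induction, $L_\beta(t)$ and $L_\delta(t)$ have the same first
  $l$ elements for all $t$. So each $L_\delta(x)$ is infinite, and
  $N^\delta_s=N^\beta_s$ when $|s|<l$. The last part of (6) now follows by
  induction on $\gamma$.
\end{proof}

\section{Borel classes modulo meager sets}\label{category}

We view separable metric spaces as subspaces of $\HH=[0,1]^\N$, extend Borel
functions to Borel maps from $\HH$ to $\HH$, and use $\iota$ to denote the
identity on $\HH$. A set \emph{separates} $C$ from $D$ if it contains $C$ and
is disjoint from $D$. By compactness, $\psi$ is $\bS{\eta}$-measurable on $C$
if and only if some $\bS{\eta}$ set separates $C\cap\psi^{-1}(U)$ from
$C\cap\psi^{-1}(V)$ whenever $U$ and $V$ are open sets with disjoint
closures. It is enough to consider finite unions of basic open sets.

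We will use Kuratowski's theorem that every $\bS{\eta}$-measurable map from a
subset of $\HH$ to $\HH$ has a $\bS{\eta}$-measurable extension to a
$\bP{\eta+1}$ set (see \cite[\S35.VI]{Kuratowski}).

\begin{proposition}\label{category:extension}
  Suppose that $\eta<\zeta$, $C\subseteq X$, and $\psi$ is
  $\bS{\zeta}$-measurable on $X$ and $\bS{\eta}$-measurable on $C$. Then
  $\psi$ is $\bS{\eta}$-measurable on a relatively $\bP{\zeta}$ subset of
  $X$ containing $C$.
\end{proposition}

\begin{proof}
  Take the set of points of $X$ at which Kuratowski's extension of
  $\psi\restriction C$ is defined and agrees with $\psi$.
\end{proof}

Suppose that $Z\subseteq\HH$ is equipped with a Polish topology finer than
the one it inherits. Let $\B$ be the complete Boolean algebra of Borel
subsets of $Z$ modulo meager sets, and let $[C]$ denote the class of
$C\cap Z$. Two elements of $\B$ \emph{meet} if their infimum is non-zero.

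An element of $\B$ is \emph{$\beta$-open} if it is the class of a
$\bS{1+\beta}$ subset of $\HH$, and \emph{$\beta$-closed} if its complement
is $\beta$-open. We also allow $\beta=-1$, declaring $0$ and $1$ to be the
only $(-1)$-open elements. As $\B$ satisfies the countable chain condition,
there is a least $\beta$-closed element $\cl_\beta(a)$ above each $a\in\B$.
The map $\cl_\beta$ preserves finite joins, and
$d\wedge\cl_\beta(a)\le\cl_\beta(d\wedge a)$ whenever $d$ is $\beta$-open. If
$\gamma<\beta$, then every $\gamma$-closed element $d$ is both $\beta$-open
and $\beta$-closed, so $d\wedge\cl_\beta(a)=\cl_\beta(d\wedge a)$.

Given a Borel map $\psi\colon\HH\to\HH$, let $\psi[a]$ be the least closed
set $C$ with $a\le[\psi^{-1}(C)]$. It is non-empty when $a\neq0$. We say that
$\psi$ is \emph{$\beta$-continuous} on $a$ if it is
$\bS{1+\beta}$-measurable on some representative of $a$, or constant on one
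when $\beta=-1$. Equivalently, for all open sets $U$ and $V$ with disjoint
closures, some $\beta$-open element lies above $a\wedge[\psi^{-1}(U)]$ and
does not meet $a\wedge[\psi^{-1}(V)]$. We say that $\psi$ has \emph{rank}
$\beta$ on $a\neq0$ if it is $\beta$-continuous on $a$, but for no
$\gamma<\beta$ is it $\gamma$-continuous on a non-zero element below $a$.
Below every non-zero element there is one on which $\psi$ has a rank.

\begin{proposition}\label{category:basic}
  Suppose that $\psi$ is $\beta$-continuous on $c$ and $a,b\le c$.
  \begin{enumerate}
    \item If $a\le\cl_\beta(b)$, then $\psi[a]\subseteq\psi[b]$.
    \item If $\gamma<\beta$ and $\psi$ is $\gamma$-continuous on $b$, then
      it is $\gamma$-continuous on $c\wedge\cl_\beta(b)$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  For (1), note that $c\wedge[\psi^{-1}(\psi[b])]=c\wedge d$ for some
  $\beta$-closed $d$, and that $b\le d$, so $a\le d$. Part (2) follows from
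  (1) if $\gamma=-1$, and from Proposition \ref{category:extension}
  otherwise.
\end{proof}

The following consequence of Louveau's work is our only use of effective
descriptive set theory.

\begin{proposition}\label{category:topology}
  Suppose that $A,B\subseteq X\subseteq\HH$ are analytic and
  $\phi\colon\HH\to\HH$ is Borel. Then there is a space $Z\subseteq X$ as
  above on which $\phi$ is continuous, in which $A\cap Z$ and $B\cap Z$ are
  clopen, and for which the following hold:
  \begin{enumerate}
    \item If no $\bS{\xi}$ set separates $A$ from $B$, then $[A]$ meets
      $\cl_\lambda([B])$.
    \item If $\phi\restriction X$ is not $\sigma$-$\bS{<\xi}$-measurable,
      then there exists $a\neq0$ such that for no $\beta<\lambda$ is $\phi$
      $\beta$-continuous on an element meeting $a$.
    \item If $\phi\restriction X$ is not $\sigma$-$\bS{<\xi}$-measurable
      with $\bS{\xi}$ witnesses, then there exists $a\neq0$ such that for no
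      $\beta<\lambda$ is $\phi$ $\beta$-continuous on a $\lambda$-open
      element meeting $a$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  By relativizing, we can assume that $A$, $B$, and $X$ are $\Sigma^1_1$,
  $\phi$ is $\Delta^1_1$, and $\xi$ is recursive. Let $Z$ be
  $\{x\in X\mid\omega_1^x=\omega_1^{\mathrm{CK}}\}$, with the topology
  generated by the traces of $\Sigma^1_1$ sets. This topology is Polish,
  these traces are clopen, and $Z$ intersects every non-empty $\Sigma^1_1$
  subset of $X$ (see, for example, \cite{Lecomte}). In particular, a
  $\Sigma^1_1$ subset of $X$ whose class is $0$ is empty.

  Louveau's theorem \cite{Louveau} states that if $\eta$ is recursive and a
  $\bS{\eta}$ set separates one $\Sigma^1_1$ set from another, then so does
  a $\bS{\eta}$ set with a $\Delta^1_1$ code. Call a set \emph{$\eta$-basic}
  if it is both $\Sigma^1_1$ and $\bS{\eta}$. For each $\Sigma^1_1$ set $D$,
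  let $E_\eta(D)$ be the union of the $\eta$-basic sets disjoint from $D$.
  It is also the union of the $\bS{\eta}$ sets with $\Delta^1_1$ codes that
  are disjoint from $D$, so it is both $\bS{\eta}$ and $\Pi^1_1$.

  \begin{lemma}[Louveau]\label{category:louveau}
    Suppose that $1\le\eta\le\xi$ and $G\subseteq\HH$ is $\bS{\eta}$. Then
    $[G]$ is the class of a union of $\eta$-basic sets. Moreover, if
    $C,D\subseteq X$ are $\Sigma^1_1$, $[C]\le[G]$, and $[D]\wedge[G]=0$,
    then a $\bS{\eta}$ set separates $C$ from $D$.
  \end{lemma}

  \begin{proof}
    The first claim is clear for $\eta=1$. For $\eta>1$, it is enough to
    consider a $\bP{\zeta}$ set $G$, where $\zeta<\eta$. By induction, we
    can assume that its complement is a union of $\zeta$-basic sets. By the
    Baire property, $[G]$ is the class of a union of $\Sigma^1_1$ sets
    $D\subseteq X$. Each of these is disjoint from the $\zeta$-basic sets
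    just mentioned, so $D\subseteq\HH\setminus E_\zeta(D)\subseteq G$, and
    the middle set is $\eta$-basic.

    For the second claim, we can now assume that $G$ is a union of
    $\eta$-basic sets. Then $G\subseteq E_\eta(D)$, so the $\Sigma^1_1$ set
    $C\setminus E_\eta(D)$ has class $0$, and is therefore empty.
  \end{proof}

  This yields (1). Call a set $C$ \emph{simple} if $\phi$ is
  $\bS{\eta}$-measurable on $C\cap X$ for some $\eta<\xi$. When $C$ is
  $\Sigma^1_1$, this says that there exists $\eta<\xi$ such that, for all
  finite unions $U$ and $V$ of basic open sets with disjoint closures, there
  is a $\Delta^1_1$ code for a $\bS{\eta}$ set separating
  $C\cap X\cap\phi^{-1}(U)$ from $C\cap X\cap\phi^{-1}(V)$. So simplicity is
  $\Pi^1_1$ on $\Sigma^1_1$, and the first reflection theorem (see, for
  example, \cite[\S1]{HMS}) ensures that every simple $\Sigma^1_1$ set is
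  contained in a simple $\Delta^1_1$ set. By Louveau's theorem, every simple
  $\xi$-basic set is then contained in a simple $\bS{\xi}$ set with a
  $\Delta^1_1$ code.

  To see (3), let $E$ be the union of the simple $\xi$-basic sets. The
  previous paragraph shows that $E$ is $\Pi^1_1$, and $X\nsubseteq E$ by
  hypothesis, so $a=[X\setminus E]$ is non-zero. If $\beta<\lambda$ and
  $\phi$ is $\beta$-continuous on a $\lambda$-open element $b$, then Lemma
  \ref{category:louveau} ensures that $b$ is the class of a union of
  $\xi$-basic sets, and that each of these is simple, thus $a\wedge b=0$.
  The proof of (2) is the same, with $\Sigma^1_1$ sets in place of
  $\xi$-basic sets.
\end{proof}

\section{Realizations of finite forests}\label{forests}

A \emph{forest} is a finite disjoint union of finite rooted trees in which
each edge carries a countable ordinal, called its \emph{level}. A
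\emph{realization} of a forest $F$ is a map $f\colon F\to\B\setminus\{0\}$
such that $f(v)\le\cl_\beta(f(w))$ whenever $w$ is a child of $v$ and the
edge between them has level $\beta$. A \emph{refinement} of $f$ is a
realization $g\le f$. Note that the value at a root can always be replaced
with a smaller non-zero element.

\begin{proposition}\label{forests:diameter}
  Suppose that $f$ is a realization, $\psi\colon\HH\to\HH$ is Borel, and
  $\epsilon>0$. Then $f$ has a refinement $g$ for which every $\psi[g(v)]$
  has diameter less than $\epsilon$.
\end{proposition}

\begin{proof}
  As $\HH$ is compact, it is enough to show that if
  $f(w)=\bigvee_{i<m}b_i$, then there is a refinement $g$, differing from
  $f$ only at $w$ and its ancestors, with $g(w)\le b_i$ for some $i$. This
  is clear if $w$ is a root. Otherwise, let $v$ be the parent of $w$ and
  $\beta$ the level of the edge between them. Then
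  $f(v)=\bigvee_{i<m}f(v)\wedge\cl_\beta(b_i)$, so by induction we can
  arrange that $g(v)\le\cl_\beta(b_i)$ for some $i$, and set $g(w)=b_i$.
\end{proof}

Fix a root $r$. For $v\neq r$, let $\mu(v)$ be the least level along the path
from $r$ to $v$, or $-1$ if $v$ is in another tree. Every realization
satisfies $f(r)\le\cl_{\mu(v)}(f(v))$. We say that $f$
\emph{$\psi$-separates} $r$ from a set $W$ of vertices if
$\psi[f(r)]\cap\psi[f(w)]=\emptyset$ for all $w\in W$. This property passes
to refinements. Proposition \ref{category:basic} shows that continuity of
$\psi$ can prevent separation. We next prove a converse.

\begin{proposition}\label{forests:separation}
  Suppose that $f$ is a realization of $F$, $\psi\colon\HH\to\HH$ is Borel,
  $W\subseteq F\setminus\{r\}$, $\mu(w)\le\beta$ for all $w\in W$, and no
  refinement of $f$ $\psi$-separates $r$ from $W$. Then every non-zero
  $e\in\B$ meets a $(\beta+1)$-open element $d$ such that $f(r)\wedge d$ is
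  a finite join of elements on which $\psi$ is $\beta$-continuous, each of
  the form $f(r)\wedge d\wedge[\psi^{-1}(U)]$ with $U$ open. In particular,
  $\psi$ is $\beta$-continuous on a non-zero element below $f(r)$.
\end{proposition}

\begin{proof}
  Make the other roots into children of $r$, using edges of level $-1$. This
  does not change the notion of realization. For each open set
  $V\subseteq\HH$, define $f_V$ by recursion from the leaves, setting
  \[
    f_V(v)=f(v)\wedge p_V(v)\wedge\bigwedge_w\cl_{\gamma(v,w)}(f_V(w)).
  \]
  Here $w$ ranges over the children of $v$, $\gamma(v,w)$ is the level of
  the corresponding edge, and $p_V(v)$ is $\neg[\psi^{-1}(V)]$ if $v\in W$
  and $1$ otherwise.

  If $f_V(r)\neq0$, then $f_V$ is a refinement of $f$, and
  $\psi[f_V(w)]\cap V=\emptyset$ for all $w\in W$. So $f_V(r)$ does not meet
  $[\psi^{-1}(V)]$, since otherwise it would meet $[\psi^{-1}(C)]$ for some
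  closed $C\subseteq V$, and shrinking it accordingly would separate $r$
  from $W$.

  \begin{lemma}
    There is a $\beta$-open element $d_V$ with
    $f_V(r)=f(r)\wedge\neg d_V$.
  \end{lemma}

  \begin{proof}
    We show by induction that if every edge between $r$ and $v$ has level
    greater than $\beta$, then $f_V(v)$ is the infimum of $f(v)$ and a
    $\beta$-closed element. Such a vertex is not in $W$, and its edges of
    level at most $\beta$ contribute $\beta$-closed terms. If $w$ is a child
    of $v$ at a level $\gamma>\beta$, then $f_V(w)=f(w)\wedge c$ for some
    $\beta$-closed $c$, so $\cl_\gamma(f_V(w))=\cl_\gamma(f(w))\wedge c$,
    and $f(v)\le\cl_\gamma(f(w))$.
  \end{proof}

  \begin{lemma}\label{forests:counting}
    If $V_0,\dots,V_{|W|}$ are pairwise disjoint open sets, then
    $f(r)\wedge\bigwedge_i d_{V_i}=0$.
  \end{lemma}

  \begin{proof}
    Let $N_v$ be the number of elements of $W$ among $v$ and its
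    descendants. We show by induction that $f(v)$ is the join of any $N_v+1$
    of the elements $f_{V_i}(v)$. For each child $w$ of $v$, the join of any
    $N_w+1$ of the elements $\cl_{\gamma(v,w)}(f_{V_i}(w))$ is above $f(v)$.
    So, after choosing representatives and discarding a meager set, each
    point of $f(v)$ is omitted by at most $N_w$ of them. It is omitted by at
    most one of the elements $p_{V_i}(v)$, and by none if $v\notin W$. It is
    therefore omitted by at most $N_v$ of the elements $f_{V_i}(v)$.
  \end{proof}

  We have shown that $f(r)\wedge[\psi^{-1}(V)]\le d_V$ for all open $V$. We
  can assume that $e\le\cl_\beta(f(r))$, since otherwise
  $d=\neg\cl_\beta(f(r))$ is as desired. Then every $\beta$-open element
  that meets $e$ also meets $f(r)$. So Lemma \ref{forests:counting} yields a
  largest $m$ for which there are open sets $V_1,\dots,V_m$, with pairwise
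  disjoint closures, such that $e'=e\wedge\bigwedge_i d_{V_i}$ is non-zero.
  Set $d=\cl_\beta(e')\wedge\bigwedge_i d_{V_i}$. This is a
  $(\beta+1)$-open element above $e'$, and every $\beta$-open element that
  meets $d$ also meets $e'$.

  If the closure of $V$ is disjoint from those of the sets $V_i$, then the
  maximality of $m$ ensures that $d\wedge d_V=0$. Thus
  $\psi[f(r)\wedge d]\subseteq\bigcup_i\overline{V_i}$. Fix open sets
  $U_i\supseteq\overline{V_i}$ with pairwise disjoint closures. If
  $V,V'\subseteq U_i$ are open sets with disjoint closures, then
  $d\wedge d_V\wedge d_{V'}=0$, since otherwise we could replace $V_i$ with
  $V$ and $V'$. So $d_V$ lies above $f(r)\wedge d\wedge[\psi^{-1}(V)]$ and
  does not meet $f(r)\wedge d\wedge[\psi^{-1}(V')]$. It follows that $\psi$
  is $\beta$-continuous on $f(r)\wedge d\wedge[\psi^{-1}(U_i)]$. For the
  last claim, take $e=f(r)$.
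\end{proof}

\section{Schemes}\label{schemes}

Here we turn sequences of realizations into continuous maps on $\Cantor$.
Fix sets $L_\beta(t)$ as in Proposition \ref{stages:existence}, as well as a
non-empty set $Q\subseteq2^{<\N}$ such that $L_\lambda(t)\subseteq Q$ for all
$t\in Q$, and put $P=\{x\in\Cantor\mid L_\lambda(x)\subseteq Q\}$. Every
$\tau_\lambda$-closed set $P$ is of this form, with
$Q=\{\emptyset\}\cup\{t\mid N^\lambda_t\cap P\neq\emptyset\}$. The sequences
in $Q$ are \emph{inner}, and the others are \emph{outer}. An \emph{exit} is
an outer sequence $t$ for which $t^\lambda$ is inner. When $t$ is outer, we
use $\ex(t)$ to denote the unique exit in $L_\lambda(t)$.

For $t\in2^{<\N}$, let $D_t$ be the finite set
$\{\beta<\lambda\mid n_\beta\le|t|\}$, so that $D_\emptyset=\emptyset$.
Recursively define a finite tree $T_t$ of sequences of ordinals, consisting
of:
\begin{itemize}
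  \item The root $\emptyset$, which is given the \emph{label} $t$.
  \item The sequences $(\beta)\conc v$, where $\beta\in D_t$ and
    $v\in T_{t^{\beta+1}}$. Such a sequence inherits the label of $v$, if
    there is one.
  \item The sequence $(\lambda)$, if $t$ is inner. It has no label.
\end{itemize}
The edge from $v$ to $v\conc(\beta)$ has level $\beta$. The subtree at a
vertex with label $s$ is a copy of $T_s$, and the labels of the vertices
other than the root are shorter than $t$. We call a vertex \emph{inner} or
\emph{outer} according to its label, and \emph{spare} if it has none. The
spare vertices are the leaves $v\conc(\lambda)$, where $v$ is inner.

Fix an enumeration $(t_n)_{n\in\N}$ of $2^{<\N}$ in order of length. Let
$F_n$ be the disjoint union of $T_{t_0},\dots,T_{t_n}$, and let $r_n$ be the
root of $T_{t_n}$. It is the only vertex of $F_n$ with label $t_n$. Let
$\mu_n$ be the function $\mu$ associated with $r_n$, extended by
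$\mu_n(r_n)=\lambda$.

Suppose that $n>0$ and $t=t_n$. We define vertices $w_\beta\in T_{t^0}$, for
$\beta\le\lambda$, such that $w_\beta$ has label $t^\beta$ and all of its
entries are less than $\beta$. Let $w_0$ be the root. By Proposition
\ref{stages:existence}(4), we can pass from $t^\beta$ to $t^{\beta+1}$ by
applying the map $s\mapsto s^{\beta+1}$ some number $j\ge0$ of times. Each
$s$ to which it is applied lies in $L_\beta(t)\setminus L_{\beta+1}(t)$, so
$\beta\in D_s$ by Proposition \ref{stages:existence}(5). We can therefore
obtain $w_{\beta+1}$ by appending $j$ copies of $\beta$ to $w_\beta$. Below a
limit ordinal $\delta$, the sequence $t^\beta$ is eventually equal to
$t^\delta$, and we let $w_\delta$ be the eventual value of $w_\beta$.

Define $o_n\colon F_n\to F_{n-1}$ to be the identity on $F_{n-1}$, and to
send $T_t$ into $T_{t^0}$ as follows:
\begin{itemize}
  \item If $\beta<\lambda$, then $o_n((\beta)\conc v)=w_{\beta+1}\conc v$.
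  \item If $t$ is inner, then $o_n((\lambda))=w_\lambda\conc(\lambda)$.
  \item If $t$ is an exit, then $o_n(r_n)=w_\lambda\conc(\lambda)$.
    Otherwise, $o_n(r_n)=w_\lambda$.
\end{itemize}
Away from $r_n$, this map preserves labels and sends spare vertices to spare
vertices.

A \emph{level map} is a strictly increasing function
$\theta\colon\lambda+1\to\lambda+1$, extended by $\theta(-1)=-1$. Note that
$\theta(\lambda)=\lambda$. A \emph{$\theta$-realization} of $F_n$ is a
realization of the forest obtained by replacing each level $\beta$ with
$\theta(\beta)$. The functions $\mu_n$ always refer to the original levels.
The next fact is a form of the basic step in Ash's iterated priority method
\cite{Ash}, and in Lecomte's combination of the Debs--Saint Raymond theorem
with Louveau's topologies \cite{Lecomte}.

\begin{proposition}\label{schemes:extension}
  Suppose that $n>0$ and $f$ is a $\theta$-realization of $F_{n-1}$. Then
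  there is a $\lambda$-open element $d$ meeting $f(w_\lambda)$ such that the
  map $f^+$, given by $f^+(r_n)=d\wedge f(o_n(r_n))$ and
  $f^+(v)=f(o_n(v))$ for $v\neq r_n$, is a $\theta$-realization of $F_n$. If
  $t_n$ is an exit, then $d\wedge f(w_\lambda)\le\cl_\lambda(f^+(r_n))$.
\end{proposition}

\begin{proof}
  For $\delta\le\lambda$, let $d_\delta$ be the infimum of the finitely many
  elements $\cl_{\theta(\beta)}(f(w_{\beta+1}))$, where
  $\beta\in D_{t_n}\cap\delta$. It is $\theta(\delta)$-open. We check by
  induction that it meets $f(w_\delta)$. This is clear at $0$, and at limit
  ordinals both elements have already stabilized. If it holds at $\delta$,
  then the fact that
  $f(w_\delta)\le\cl_{\theta(\delta)}(f(w_{\delta+1}))$ ensures that
  $0\neq d_\delta\wedge f(w_{\delta+1})\le d_{\delta+1}$.

  Set $d=d_\lambda$. The last claim holds because $d$ is $\lambda$-open and
  $f(w_\lambda)\le\cl_\lambda(f(w_\lambda\conc(\lambda)))$, so
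  $f^+(r_n)\neq0$ in all cases. The definition of $d$ takes care of the
  edges at $r_n$ of level less than $\lambda$, and $o_n$ sends every other
  edge to an edge of the same level.
\end{proof}

\begin{proposition}\label{schemes:threads}
  For all $x\in\Cantor$, there are vertices $x[n]\in F_n$ such that
  $o_{n+1}(x[n+1])=x[n]$ and the following hold for all $n\in\N$:
  \begin{enumerate}
    \item $x[n]\in T_{t_n}$ if and only if $t_n\sqsubseteq x$.
    \item $x[n]=r_n$ if and only if $t_n\in L_\lambda(x)$ and either
      $x\in P$ or $t_n$ is outer.
    \item $x[n]$ is inner if and only if $x\in P$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let $M$ be the infinite set of $n$ satisfying the right-hand side of (2).
  Start at $r_n$, where $n\in M$, and apply $o_n,o_{n-1},\dots$ in turn. By
  downward induction, the resulting vertex of $F_j$ lies in $T_t$, where $t$
  is the longest initial segment of $x$ among $t_0,\dots,t_j$. Moreover, it
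  has label $t_m$, where $m$ is the largest element of $M$ with $m\le j$,
  and is spare if there is no such $m$. In particular, it is $r_j$ exactly
  when $j\in M$. So it does not depend on the choice of $n\ge j$ in $M$, and
  we can take it to be $x[j]$.
\end{proof}

Suppose now that $\phi\colon\HH\to\HH$ is Borel and continuous on $Z$. Fix a
compatible complete metric on $Z$, and identify each element of $\B$ with the
regular open subset of $Z$ representing it. A \emph{scheme} is a sequence
$(f_n)_{n\in\N}$, where $f_n$ is a $\theta_n$-realization of $F_n$ for some
level map $\theta_n$, such that for all $n>0$:
\begin{enumerate}
  \item[(S1)] $f_n\le f_{n-1}\circ o_n$.
  \item[(S2)] The sets $\iota[f_n(v)]$ and $\phi[f_n(v)]$ have diameter at
    most $2^{-n}$ for all $v\in F_n$.
  \item[(S3)] In $Z$, the set $f_n(r_n)$ has diameter at most $2^{-n}$, and
    its closure is contained in $f_{n-1}(o_n(r_n))$.
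\end{enumerate}
Every refinement of $f_{n-1}^+$ has a further refinement satisfying these
conditions: apply Proposition \ref{forests:diameter} and then shrink the
value at $r_n$. We associate with a scheme the sets
\[
  W_n=\{v\in F_n\mid\phi[f_n(v)]\cap\phi[f_n(r_n)]\neq\emptyset\}.
\]

\begin{remark}\label{schemes:bounds}
  By (S1) and induction, $f_n(v)\le f_0(r_0)$ if $v$ is inner, and
  $f_n(v)\le f_0((\lambda))$ otherwise. Similarly, if $v$ has an outer label
  $s$ and $\ex(s)=t_m$, then $f_n(v)\le f_m(r_m)$.
\end{remark}

\begin{proposition}\label{schemes:limit}
  Suppose that $(f_n)_{n\in\N}$ is a scheme. Then there is a continuous map
  $\pi\colon\Cantor\to\HH$ such that $\pi(x)\in f_n(x[n])$ for all $n$ and
  $x$. Moreover:
  \begin{enumerate}
    \item If $f_n$ $\iota$-separates $r_n$ from $F_{n-1}$ for all $n>0$,
      then $\pi$ is injective.
    \item $(\phi\circ\pi)(y_i)\to(\phi\circ\pi)(x)$ if and only if, for each
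      $n>0$ with $x[n]=r_n$, all but finitely many $i$ satisfy
      $y_i[n]\in W_n$.
  \end{enumerate}
  In particular, $(W_n)_{n>0}$ determines $\phi\circ\pi$ up to equivalence.
\end{proposition}

\begin{proof}
  The sets $f_n(x[n])$ decrease, and $x[n]=r_n$ infinitely often, so (S3)
  ensures that they have a unique common point $\pi(x)$. As $\iota$ and
  $\phi$ are continuous on $Z$, it follows that $\pi(x)\in\iota[f_n(x[n])]$
  and $(\phi\circ\pi)(x)\in\phi[f_n(x[n])]$. If $n>0$ and
  $t_n\sqsubseteq x$, then $\iota[f_n(r_n)]\subseteq\iota[f_n(x[n])]$ by
  Proposition \ref{category:basic}. So the extensions of $t_n$ are sent into
  a set of diameter at most $2^{1-n}$, thus $\pi$ is continuous.

  To see (1), note that if $x\neq y$, then there exists $n$ with $x[n]=r_n$
  and $y[n]\in F_{n-1}$. To see (2), suppose that $n>0$ and $x[n]=r_n$. If
  $y[n]\in W_n$, then $(\phi\circ\pi)(y)$ is within $2^{1-n}$ of
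  $(\phi\circ\pi)(x)$. Otherwise, it lies in the closed set
  $\bigcup_{v\notin W_n}\phi[f_n(v)]$, which omits $(\phi\circ\pi)(x)$.
  Finally, (2) determines the fibers of $\phi\circ\pi$, by considering
  constant sequences, as well as the topology on its image.
\end{proof}

\section{Canonical forms}\label{canonical}

Here we prove Theorem \ref{intro:canonical}. The \emph{$\theta$-threshold} of
$\gamma\ge-1$ is the least $\nu\ge-1$ with $\theta(\nu)\ge\gamma$, or
$\lambda$ if there is none.

\begin{proposition}\label{canonical:rank}
  Suppose that $f$ is a $\theta$-realization of $F_n$, $\psi$ has rank
  $\gamma$ on an element $c\ge f(r_n)$, and $\nu$ is the $\theta$-threshold
  of $\gamma$.
  \begin{enumerate}
    \item Some refinement of $f$ $\psi$-separates $r_n$ from
      $\{v\mid\mu_n(v)<\nu\}$.
    \item If $v$ is not spare, $f(v)\le c$, and $\mu_n(v)\ge\nu$, then
      $\psi[f(r_n)]\subseteq\psi[f(v)]$.
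  \end{enumerate}
\end{proposition}

\begin{proof}
  The finitely many vertices in (1) satisfy $\theta(\mu_n(v))<\gamma$, so
  Proposition \ref{forests:separation} applies. In (2), either $v=r_n$, or
  $\mu_n(v)<\lambda$ and therefore $\theta(\mu_n(v))\ge\gamma$, in which
  case Proposition \ref{category:basic} applies.
\end{proof}

Write $\lambda=\omega^{\epsilon_1}+\dots+\omega^{\epsilon_k}$, where
$\epsilon_1\ge\dots\ge\epsilon_k$, and let $\lambda_j$ be the sum of the
first $j$ terms. The \emph{blocks} are the $k+2$ sets $\{-1\}$,
$[\lambda_j,\lambda_{j+1})$ for $j<k$, and $[\lambda,\omega_1)$. Let
$\gamma^*$ denote the least element of the block containing $\gamma$. As
powers of $\omega$ are additively indecomposable, if $\gamma$ and
$\nu\le\nu+\zeta$ are all in $[\lambda_j,\lambda_{j+1})$, then so is
$\gamma+\zeta$.

\begin{theorem}\label{canonical:main}
  Theorem \ref{intro:canonical} holds with
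  $|\mathcal{F}|\le10(k+1)(k+2)$.
\end{theorem}

\begin{proof}
  Apply Proposition \ref{stages:existence} to $\{P\}$, and fix a set $Q$
  giving rise to $P$. Given $\phi$, $A$, and $B$, fix $Z$ as in Proposition
  \ref{category:topology}. We will assign one of at most $10(k+1)(k+2)$
  \emph{types} to these data. We will then build a scheme such that
  $f_0(r_0)\le[A]$, $f_0((\lambda))\le[B]$, each $f_n$ $\iota$-separates
  $r_n$ from $F_{n-1}$, and $(W_n)_{n>0}$ depends only on the type. By
  Propositions \ref{schemes:threads} and \ref{schemes:limit}, it then
  suffices to put one function $\phi\circ\pi$ into $\mathcal{F}$ for each
  type that occurs.

  \medskip\noindent\emph{The type.}
  Set $b=[B]$ and $a=[A]\wedge\cl_\lambda(b)$. We will shrink these elements
  finitely many times, maintaining that $0\neq a\le\cl_\lambda(b)$. Call
  $c\le b$ \emph{large} if $\cl_\lambda(c)$ meets $a$. If a finite join is
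  large, then so is one of its terms. To \emph{restrict} to a large element
  $c$ is to replace $(a,b)$ with $(a\wedge\cl_\lambda(c),c)$. Each property
  arranged below survives the later restrictions.

  The set $C$ of isolated points of $Z$ is countable, so $[C]$ is
  $\lambda$-closed, as $\xi\ge3$. It does not meet $a$, since the class of
  each singleton is $\lambda$-open and $a\wedge b=0$. By restricting to
  $b\wedge\neg[C]$, we can assume that $\iota$ has rank $0$ on $a\vee b$. By
  shrinking $a$, we can assume that $\phi$ has a rank $\alpha$ on $a$.

  We say that we are in the \emph{attached} case if
  $\phi[a']\subseteq\phi[b']$ whenever $a'\le a$, $b'\le b$, and
  $a'\le\cl_\lambda(b')$. Otherwise, by passing to a counterexample and
  shrinking $a'$, we can assume that $\phi[a]\cap\phi[b]=\emptyset$. We call
  this the \emph{detached} case.

  If there exists $\beta<\lambda$ for which $\phi$ is $\beta$-continuous on
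  a large element, then fix the least such $\beta\ge-1$ and restrict to such
  an element. As $a\le\cl_{\beta+1}(b)$, Kuratowski's theorem yields a Borel
  map $\psi$ that is $\beta$-continuous on $a\vee b$ and agrees with $\phi$
  on $b$, modulo a meager set. (If $\beta=-1$, take $\psi$ constant.) If
  there is no such $\beta$, then set $\beta=\lambda$ and $\psi=\phi$. In
  both cases:
  \begin{equation}\tag{$*$}
    \text{For no $\gamma<\beta$ is $\psi$ $\gamma$-continuous on a large
      element.}
  \end{equation}

  \begin{lemma}\label{canonical:psi}
    Suppose that $\beta<\lambda$. Then $\psi$ has rank $\beta$ on $a$. In
    the attached case, $\psi$ agrees with $\phi$ on $a\vee b$ modulo a
    meager set, so $\alpha=\beta$.
  \end{lemma}

  \begin{proof}
    If $\gamma<\beta$ and $\psi$ is $\gamma$-continuous on a non-zero
    $a'\le a$, then it is $\gamma$-continuous on $b\wedge\cl_\beta(a')$ by
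    Proposition \ref{category:basic}. This element is large, because
    $\cl_\beta(a')$ is $\lambda$-open and meets $a$, contradicting $(*)$.

    If $\phi$ and $\psi$ do not agree on $a$, then there are a non-zero
    $a'\le a$ and an open set $V$ with $\psi[a']\subseteq V$ and
    $\phi[a']\cap\overline{V}=\emptyset$. Set $b'=b\wedge[\psi^{-1}(V)]$.
    As $\psi$ is $\lambda$-continuous on $a\vee b$, we have
    $a'\le\cl_\lambda(b')$. But $\phi[b']\subseteq\overline{V}$, so we are
    not in the attached case.
  \end{proof}

  Let $b_\gamma$ be the join of the elements below $b$ on which $\psi$ has
  rank $\gamma$. These elements partition $b$. If $\beta<\lambda$ and
  $b_\beta$ is large, then restrict to it, so that $\psi$ has rank $\beta$
  on $a\vee b$. We call this the \emph{homogeneous} case, and the remaining
  case \emph{split}.

  \begin{lemma}\label{canonical:split}
    In the split case, $\beta\ge0$ and $\lambda\in\{\beta,\beta+1\}$, so
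    $\beta^*=\beta$.
  \end{lemma}

  \begin{proof}
    Suppose that $\beta<\lambda$. Then $\bigvee_{\gamma<\beta}b_\gamma$ is
    large, so $\beta\ge0$. Let $d$ be the join of the elements
    $\cl_\beta(c)$, where $c\le b$ and $\psi$ has rank less than $\beta$ on
    $c$. By Proposition \ref{category:basic} and Lemma \ref{canonical:psi},
    $d$ does not meet $a$. As it lies above a large element, it is not
    $\lambda$-closed. But it is $(\beta+1)$-open, so $\lambda\le\beta+1$.
  \end{proof}

  In the split case, fix a block $I$ for which
  $\bigvee_{\gamma\in I}b_\gamma$ is large, and restrict to this element. If
  there exists $\delta\in I$ for which $\bigvee_{\gamma\le\delta}b_\gamma$
  is large, then fix such a $\delta$ and restrict once more. We call this
  the \emph{bounded} case. In the remaining \emph{unbounded} case, $I$ is of
  the form $[\lambda_j,\lambda_{j+1})$ and has no largest element. For each
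  exit $t$, let $\nu(t)$ be $\min I$ in the bounded case, and the least
  element of $I$ greater than every element of $D_t\cap I$ in the unbounded
  case.

  The type records $\alpha^*$, which of the above cases hold, $\beta^*$, and
  (in the split case) $I$. It determines the function $\nu$. The number of
  types is at most
  \[
    2(k+2)\bigl((k+1)+2((k+2)+k)\bigr)=10(k+1)(k+2).
  \]

  \medskip\noindent\emph{The scheme.}
  All of our level maps will send each block into itself. Set
  $\theta_0(\lambda)=\lambda$ and $\theta_0(\lambda_j+\zeta)=\delta_j+\zeta$
  whenever $\lambda_j+\zeta<\lambda_{j+1}$, where
  $\delta_j\in[\lambda_j,\lambda_{j+1})$ is at least as large as those of
  $\alpha$, $\beta$, and (in the bounded case) $\delta$ that lie in this
  block. Then the $\theta_0$-thresholds of $\alpha$ and $\beta$ are
  $\alpha^*$ and $\beta^*$. In the bounded case, every $\gamma\le\delta$ in
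  $I$ has threshold $\min I$. Set $f_0(r_0)=a$ and $f_0((\lambda))=b$.

  We will keep these thresholds fixed. In the split case, we will also
  ensure that if $t_m$ is an exit, then $\psi$ has a rank $\gamma_m\in I$ on
  $f_m(r_m)$ whose $\theta_n$-threshold is $\nu(t_m)$ for all $n\ge m$.

  Given $f_{n-1}$ and $\theta_{n-1}$, start with $f=f_{n-1}^+$ and
  $\theta=\theta_{n-1}$. We obtain $f_n$ and $\theta_n$ by modifying these
  in three steps.

  The first step takes place only in the split case, and only when $t_n$ is
  an exit. Proposition \ref{schemes:extension} then ensures that $f(r_n)$ is
  large. In the unbounded case, remove from $f(r_n)$ the join of the
  elements $b_\gamma$ with $\gamma<\theta(\nu(t_n))$. It remains large. Now
  refine $f$ so that it $\psi$-separates $r_n$ from
  $\{v\mid\mu_n(v)<\beta\}$. To see that this is possible, note that the
  largest value $\gamma$ of $\theta\circ\mu_n$ on this set is less than
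  $\beta$, as $\beta=\beta^*$. If there were no such refinement, then we
  could apply Proposition \ref{forests:separation} with
  $e=a\wedge\cl_\lambda(f(r_n))$. The resulting element $d$ would be
  $\lambda$-open, so $f(r_n)\wedge d$ would be large, and $\psi$ would be
  $\gamma$-continuous on a large element, contradicting $(*)$.

  Next, shrink $f(r_n)$ so that $\psi$ has a rank $\gamma_n\in I$ on it. In
  the bounded case, its threshold is already $\nu(t_n)$. In the unbounded
  case, we have $\gamma_n\ge\theta(\nu(t_n))$, and we replace
  $\theta(\nu(t_n)+\zeta)$ with
  \[
    \max\{\theta(\nu(t_n)+\zeta),\gamma_n+\zeta\}
  \]
  whenever $\nu(t_n)+\zeta\in I$. The result is a level map sending each
  block into itself, for which the threshold of $\gamma_n$ is $\nu(t_n)$.
  The levels of the edges of $F_n$ are in $D_{t_n}\cup\{\lambda\}$, where
  nothing has changed, so $f$ is still a $\theta$-realization. We have only
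  increased values at elements of $I$ from $\nu(t_n)$ onward, and
  $\nu(t_m)\le\nu(t_n)$ for all earlier exits $t_m$, so the thresholds fixed
  earlier are unchanged. This completes the first step.

  In the second step, use Remark \ref{schemes:bounds} and Proposition
  \ref{canonical:rank}(1) to refine $f$ so that:
  \begin{enumerate}
    \item[(a)] It $\iota$-separates $r_n$ from $F_{n-1}$.
    \item[(b)] If $t_n$ is inner, then it $\phi$-separates $r_n$ from
      $\{v\mid\mu_n(v)<\alpha^*\}$.
    \item[(c)] If $\beta<\lambda$, and either $t_n$ is inner or we are in
      the homogeneous case, then it $\psi$-separates $r_n$ from
      $\{v\mid\mu_n(v)<\beta^*\}$.
    \item[(d)] If $t_n$ is outer and we are in the split case, then it
      $\psi$-separates $r_n$ from $\{v\mid\mu_n(v)<\nu(\ex(t_n))\}$.
  \end{enumerate}

  In the third step, fix a positive $\epsilon<2^{-n}$ which is less than
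  every non-zero distance between $\psi[f(r_n)]$ and a set of the form
  $\psi[f(v)]$. Apply Proposition \ref{forests:diameter} to $\iota$, $\phi$,
  and $\psi$, and then shrink the value at $r_n$ so as to obtain (S3). This
  completes the construction.

  \medskip\noindent\emph{The sets $W_n$.}
  In the split case, we must also keep track of separations inherited from
  earlier stages. The \emph{anchor} $\hat v$ of a vertex $v$ is obtained by
  deleting the longest final segment of $v$ whose entries are all at least
  $\beta$. It is never spare. If it has an outer label $s$, then we say that
  $\ex(s)$ \emph{owns} $v$. Otherwise, $v$ has no owner.

  \begin{lemma}\label{canonical:owners}
    In the split case, if an exit owns $v\in F_n$ but not $w\in F_n$, then
    $\psi[f_n(v)]\cap\psi[f_n(w)]=\emptyset$.
  \end{lemma}

  \begin{proof}
    No vertex of $F_0$ has an owner, so suppose that $n>0$ and the lemma
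    holds at $n-1$. Set $t=t_n$ and
    $R=\{v\mid\hat v=r_n\}=\{v\mid\mu_n(v)\ge\beta\}$. If $v\notin R$, then
    $o_n(\hat v)$ is the anchor of $o_n(v)$, as the entries of
    $w_{\gamma+1}$ are less than $\beta$ whenever $\gamma<\beta$. So $v$ and
    $o_n(v)$ have the same owner, or both have none. If $v\in R$, then
    $o_n(v)$ is obtained from $w_\beta$ by appending entries that are at
    least $\beta$, so its anchor is $w_\beta$, whose label is $t^\beta$.

    If $t$ is outer but not an exit, then $t^\lambda$ is outer. Lemma
    \ref{canonical:split} and Proposition \ref{stages:existence}(4) ensure
    that $t^\lambda\in L_\lambda(t^\beta)$, so $t^\beta$ is outer and
    $\ex(t^\beta)=\ex(t)$. If $t$ is inner and $\beta=\lambda$, then
    $t^\beta$ is inner. In both cases, $o_n$ preserves ownership on all of
    $F_n$, and the conclusion follows from (S1).

    Otherwise, either $t$ is an exit, or $t$ is inner and $\beta<\lambda$.
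    So $r_n$ was $\psi$-separated from $F_n\setminus R$ in the first step or
    in (c). Moreover, $\psi[f_n(r_n)]\subseteq\psi[f_n(v)]$ for all
    $v\in R$. This follows from Proposition \ref{category:basic} if
    $\beta<\lambda$, and $R=\{r_n\}$ otherwise. Our choice of $\epsilon$
    therefore ensures that $\psi[f_n(v)]\cap\psi[f_n(w)]=\emptyset$ whenever
    $v\in R$ and $w\notin R$. Pairs outside of $R$ are handled by (S1), and
    pairs within $R$ have the same anchor.
  \end{proof}

  Fix $n>0$ and $v\in F_n$. In the detached case, if exactly one of $r_n$
  and $v$ is inner, then $v\notin W_n$ by Remark \ref{schemes:bounds}. We
  exclude this situation from now on. It remains to verify the following
  three descriptions, each of which depends only on the type.

  \emph{If $t_n$ is inner, then $v\in W_n$ if and only if
  $\mu_n(v)\ge\alpha^*$ and either $\beta<\lambda$ or $v$ is not outer.} The
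  first condition is necessary by (b). The second is necessary by Lemma
  \ref{canonical:owners}, since $\psi=\phi$ when $\beta=\lambda$. Suppose
  that both hold. If $v$ is inner, then $v\in W_n$ by Proposition
  \ref{canonical:rank}(2). Otherwise, we are in the attached case. If
  $\beta<\lambda$, then Lemma \ref{canonical:psi} ensures that $\phi$ is
  $\alpha$-continuous on $a\vee b$ and $\theta_n(\mu_n(v))\ge\alpha$, so
  $v\in W_n$ by Proposition \ref{category:basic}. If $\beta=\lambda$, then
  $v$ is spare, and its parent $u$ is inner with $\mu_n(u)=\mu_n(v)$. So
  $\phi[f_n(r_n)]\subseteq\phi[f_n(u)]\subseteq\phi[f_n(v)]$, by Proposition
  \ref{canonical:rank}(2) and the definition of the attached case.

  When $t_n$ is outer, the maps $\phi$ and $\psi$ agree on $f_n(r_n)$ and
  $f_n(v)$, either by Lemma \ref{canonical:psi} or because both elements are
  below $b$. So we can work with $\psi$.

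  \emph{If $t_n$ is outer and we are in the homogeneous case, then
  $v\in W_n$ if and only if $\mu_n(v)\ge\beta^*$.} This follows from (c) and
  Proposition \ref{category:basic}.

  \emph{If $t_n$ is outer and we are in the split case, then $v\in W_n$ if
  and only if $\ex(t_n)$ owns $v$ and $\mu_n(v)\ge\nu(\ex(t_n))$.} These
  conditions are necessary by Lemma \ref{canonical:owners} and (d). Suppose
  that they hold, and that $\ex(t_n)=t_m$. Then $f_n(r_n)$ and $f_n(\hat v)$
  are below $f_m(r_m)$, and $\mu_n(\hat v)\ge\mu_n(v)$, so
  $\psi[f_n(r_n)]\subseteq\psi[f_n(\hat v)]$ by Proposition
  \ref{canonical:rank}(2). If $\beta=\lambda$, then $\hat v=v$, as outer
  vertices have no spare children. If $\beta<\lambda$, then
  $\psi[f_n(\hat v)]\subseteq\psi[f_n(v)]$ by Proposition
  \ref{category:basic}. Thus $v\in W_n$.
\end{proof}

\section{Functions that do not decompose}\label{decompositions}

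Here we give two simpler applications of schemes, in which every level map is
the identity. The first proves Theorem \ref{intro:solecki}.

Fix a homeomorphism $x\mapsto((x)_m)_{m\in\N}$ of $\Cantor$ with
$(\Cantor)^\N$, as well as universal $\bS{\eta}$ sets
$U_\eta\subseteq\Cantor\times\Cantor$ for $1\le\eta<\xi$. Apply Proposition
\ref{stages:existence} to the sets
$C_{\eta,m}=\{x\in\Cantor\mid((x)_m,x)\in U_\eta\}$, and let $j_\xi$ be the
identity map from $\Cantor$ to $(\Cantor,\tau_\lambda)$. It is
$\bS{\xi}$-measurable.

\begin{theorem}\label{decompositions:solecki}
  A Borel function $\phi$ is $\sigma$-$\bS{<\xi}$-measurable if and only if
  there is no topological embedding of $j_\xi$ into $\phi$.
\end{theorem}

\begin{proof}
  For the forward implication, it is enough to show that $j_\xi$ is not
  $\sigma$-$\bS{<\xi}$-measurable. Suppose that $\eta_m<\xi$ and $j_\xi$ is
  $\bS{\eta_m}$-measurable on $X_m$ for all $m\in\N$. As $C_{\eta_m,m}$ is
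  $\tau_\lambda$-closed, there exists $z_m\in\Cantor$ such that
  $x\notin C_{\eta_m,m}\iff(z_m,x)\in U_{\eta_m}$ for all $x\in X_m$. The
  point $x$ given by $(x)_m=z_m$ is then in none of the sets $X_m$.

  Conversely, suppose that $\phi$ is not $\sigma$-$\bS{<\xi}$-measurable,
  and fix $Z$ and $a$ as in Proposition \ref{category:topology}(2). Neither
  $\phi$ nor $\iota$ is constant on a non-zero element below $a$. Set
  $Q=2^{<\N}$, and let $f_0$ be constant with value $a$. By Propositions
  \ref{forests:separation} and \ref{schemes:extension}, there is a scheme
  such that, for all $n>0$, $f_n$ $\iota$-separates $r_n$ from $F_{n-1}$ and
  $\phi$-separates $r_n$ from $\{v\mid\mu_n(v)<\lambda\}$. As $y[n]$ is
  never spare, it follows that
  \[
    y[n]\in W_n\iff y[n]=r_n\iff y\in N^\lambda_{t_n}.
  \]
  Proposition \ref{schemes:limit} now ensures that $\pi$ is injective and
  $\phi\circ\pi$ is equivalent to $j_\xi$.
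\end{proof}

We need one more fact for Theorem \ref{intro:witnesses}. For $\xi=2$, it is
the Jayne--Rogers theorem \cite{JR}, and for $\xi=3$ and Polish domains, it
is in \cite{DKSZ}. For finite $\xi$, it is an instance of the decomposability
conjecture, a solution of which was announced by Day--Marks, who also use
true stages (see \cite[\S1]{DGHT}). We give a direct proof.

\begin{proposition}\label{decompositions:jr}
  Suppose that $\phi$ is a Borel function under which pre-images of closed
  sets are $\bS{\xi}$. Then $\phi$ is $\sigma$-$\bS{<\xi}$-measurable with
  $\bS{\xi}$ witnesses.
\end{proposition}

\begin{proof}
  Suppose not, and fix $Z$ and $a$ as in Proposition
  \ref{category:topology}(3). As $\phi$ is $\bS{\xi}$-measurable,
  $[\phi^{-1}(V)]$ is $\lambda$-open for all open $V$. Fix a set
  $P\subseteq\Cantor$ that is $\bP{\xi}$ but not $\bS{\xi}$, apply
  Proposition \ref{stages:existence} to $\{P\}$, and fix a corresponding set
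  $Q$. We will build a scheme such that, for every inner vertex $v$, the
  element $f_n(v\conc(\lambda))$ is $\lambda$-open and above $f_n(v)$. Set
  $f_0(r_0)=a$ and $f_0((\lambda))=1$.

  The required property passes from $f_{n-1}$ to $f=f_{n-1}^+$. If $t_n$ is
  an exit, then Proposition \ref{schemes:extension} shows that $f(r_n)$ is
  $\lambda$-open and meets $a$. In this case, some refinement of $f$
  $\phi$-separates $r_n$ from the inner vertices. For otherwise, Proposition
  \ref{forests:separation}, applied with $e=a\wedge f(r_n)$, would yield
  $\beta<\lambda$ and a $\lambda$-open element meeting $a$ on which $\phi$
  is $\beta$-continuous.

  Fix a refinement $g$ of $f$ that achieves this separation if $t_n$ is an
  exit, satisfies (S3), and satisfies (S2) with strict inequalities. Let
  $f_n$ agree with $g$ on the labeled vertices. For each inner vertex $v$,
  fix open sets $U\supseteq\iota[g(v)]$ and $V\supseteq\phi[g(v)]$ of
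  diameter at most $2^{-n}$, and set
  $f_n(v\conc(\lambda))=f(v\conc(\lambda))\wedge[U\cap\phi^{-1}(V)]$. This
  completes the construction.

  If $y\notin P$ and $t_n$ is the exit in $L_\lambda(y)$, then $y[n]=r_n$,
  whereas $x[n]$ is inner for all $x\in P$. So $(\phi\circ\pi)(y)$ is not in
  the closure of $(\phi\circ\pi)(P)$. It follows that $P$ is the pre-image
  of a closed set under $\phi\circ\pi$, and is therefore $\bS{\xi}$, a
  contradiction.
\end{proof}

\section{Finite bases}\label{bases}

Here we deduce the remaining results. As in \S\ref{canonical}, we use $k$ to
denote the number of terms in the Cantor normal form of $\lambda$.

\begin{theorem}\label{bases:upper}
  Suppose that $\xi\ge3$ and $1\le\zeta<\omega_1$. Then the class of Borel
  functions under which the pre-image of some $\bS{\zeta}$ set is not
  $\bS{\xi}$ has a basis consisting of at most $10(k+1)(k+2)$ functions on
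  $\Cantor$.
\end{theorem}

\begin{proof}
  Apply Theorem \ref{canonical:main} to a set $P$ that is $\bP{\xi}$ but not
  $\bS{\xi}$. Suppose that $\phi\colon X\to Y$ is Borel, $C\subseteq Y$ is
  $\bS{\zeta}$, and $A=\phi^{-1}(C)$ is not $\bS{\xi}$. Taking
  $B=X\setminus A$, we obtain a topological embedding $\pi$ for which
  $\phi\circ\pi$ is equivalent to some $\phi_0\in\mathcal{F}$, so $\phi_0$
  embeds into $\phi$. As $P=(\phi\circ\pi)^{-1}(C)$, the function $\phi_0$
  is in our class. So the members of $\mathcal{F}$ in the class form a
  basis.
\end{proof}

We next show that the quadratic growth is necessary.

\begin{proposition}\label{bases:lower}
  Suppose that $\xi\ge3$. Then every basis for the class of Borel functions
  that are not $\bS{\xi}$-measurable has at least $k^2$ elements.
\end{proposition}

\begin{proof}
  Fix $P\subseteq\Cantor$ that is $\bP{\xi}$ but not $\bS{\xi}$, and apply
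  Proposition \ref{stages:existence} to $\{P\}$. For $i,j<k$, let
  $\phi_{i,j}$ be the identity map from $\Cantor$ to the disjoint union of
  $(P,\tau_{\lambda_i})$ and $(\Cantor\setminus P,\tau_{\lambda_j})$. These
  functions are in the class, so it is enough to show that no function in
  the class embeds into two of them.

  \begin{lemma}\label{bases:rigid}
    Suppose that $i<k$, $K\subseteq\Cantor$ is compact, $K\cap P$ is not
    $\bS{\xi}$, and $C\in\{K\cap P,K\setminus P\}$. Then $\lambda_i$ is the
    least ordinal $\beta$ for which the identity map from $C$ to
    $(C,\tau_{\lambda_i})$ is $\bS{1+\beta}$-measurable.
  \end{lemma}

  \begin{proof}
    The ordinal $\lambda_i$ has this property by Proposition
    \ref{stages:existence}(6). If some $\beta<\lambda_i$ does too, then
    Proposition \ref{category:extension} yields a $\bP{1+\lambda_i}$ set
    $C'$, with $C\subseteq C'\subseteq K$, on which the identity map into
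    $\tau_{\lambda_i}$ is $\bS{1+\beta}$-measurable. Write
    $\lambda=\lambda_i+\rho$. Then $P$ is $\bP{1+\rho}$ with respect to
    $\tau_{\lambda_i}$, so $C'\cap P$ is relatively $\bP{1+\beta+\rho}$ in
    $C'$. But $\beta+\omega^{\epsilon_{i+1}}\le\lambda_i$, so
    $\beta+\rho<\lambda$. As $C$ is $C'\cap P$ or $C'\setminus P$, it is
    both $\bS{\xi}$ and $\bP{\xi}$, a contradiction.
  \end{proof}

  Suppose that a Borel function $\chi\colon X\to Y$ is not
  $\bS{\xi}$-measurable, and that $\pi_1,\pi_2\colon X\to\Cantor$ are the
  first components of embeddings of $\chi$ into $\phi_{i_1,j_1}$ and
  $\phi_{i_2,j_2}$. Set $P_l=\pi_l^{-1}(P)$ and $S_l=X\setminus P_l$. Then
  each $S_l$ is $\bS{\xi}$, and $\chi$ is $\bS{\xi}$-measurable on each
  $P_l$ and $S_l$. In particular, $P_1$ is not $\bS{\xi}$.

  As $P_1$ is the pre-image of a clopen subset of $\chi(X)$, the set
  $P_1\cap S_2$ is $\bS{\xi}$, and there is a $\bS{\xi}$ set $G$ with
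  $G\cap P_2=P_1\cap P_2$. So no $\bS{\xi}$ set $H$ separates $P_1\cap P_2$
  from $S_1\cap S_2$, since otherwise $P_1=(G\cap H)\cup(P_1\cap S_2)$.
  Theorem \ref{intro:canonical} therefore yields a continuous injection
  $\pi\colon\Cantor\to X$ sending $P$ into $P_1\cap P_2$ and its complement
  into $S_1\cap S_2$. Apply Lemma \ref{bases:rigid} to
  $K=(\pi_l\circ\pi)(\Cantor)$. It shows that $\lambda_{i_l}$ is the least
  $\beta$ for which $\chi$ is $\bS{1+\beta}$-measurable on $\pi(P)$, so
  $i_1=i_2$. The same argument with $\pi(\Cantor\setminus P)$ shows that
  $j_1=j_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:baire}]
  The cases $\alpha=0$ and $\alpha=1$ are \cite[Proposition 6.2]{CPV} and
  \cite[Theorem 1]{CM}, the latter applied after replacing the range with
  its completion. For $\alpha\ge2$, apply Theorem \ref{bases:upper} and
  Proposition \ref{bases:lower} with $\zeta=1$ and $\xi=\alpha+1$. Then
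  $\lambda$ is $\alpha$ or $\alpha+1$, according to whether $\alpha$ is
  finite, so its Cantor normal form has the same number of terms as that of
  $\alpha$, or one more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:witnesses}]
  The case $\xi=2$ follows in the same way from \cite[Theorem 2]{CM}, so
  suppose that $\xi\ge3$. We claim that a Borel function $\phi$ is
  $\sigma$-$\bS{\eta}$-measurable with $\bS{\xi}$ witnesses if and only if
  it is $\sigma$-$\bS{\eta}$-measurable and pre-images of $\bS{2}$ sets
  under $\phi$ are $\bS{\xi}$.

  The forward implication holds because $\bP{\eta}\subseteq\bS{\xi}$. For
  the converse, Proposition \ref{decompositions:jr} covers the domain by
  countably many $\bS{\xi}$ sets $X_m$ on which $\phi$ is
  $\bS{\zeta_m}$-measurable, where $\zeta_m<\xi$. If $\zeta_m>\eta$, then
  Proposition \ref{category:extension} covers $X_m$ by countably many
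  relatively $\bP{\zeta_m}$ sets on which $\phi$ is $\bS{\eta}$-measurable,
  and these sets are $\bS{\xi}$.

  We therefore obtain the desired basis by adding the function $j_{\eta+1}$
  of Theorem \ref{decompositions:solecki} to the basis given by Theorem
  \ref{bases:upper} for $\zeta=2$.
\end{proof}

\end{document}
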